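\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\n}{\noindent}
\newcommand{\cyclic}[1]{\langle #1 \rangle}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Fuchs' problem for fields, domains, and groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

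\begin{abstract}
When is an abelian group the multiplicative group of a field? This question and its analogue for commutative rings appear in Fuchs' 1960 book on abelian groups. We answer the question for fields completely, in every characteristic and for groups of every cardinality. In particular, the additive group of $3$-adic integers is the multiplicative group of a field, which disproves a conjecture of Chebolu and Lockridge. We also determine the unit groups of integral domains. Finally, we show that an infinite abelian group whose torsion-free rank equals its cardinality is the unit group of a commutative ring of characteristic $0$ if and only if it has an element of order $2$.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}\label{intro}

Problem 72 in Fuchs' book \cite{fuchs} asks for a description of the unit groups of commutative rings, and the same book raises the corresponding question for fields. Following Chebolu and Lockridge \cite{cl-p}, we say that an abelian group is {\bf realizable} if it is the unit group of a commutative ring. Most work on rings concerns small groups. The realizable groups are known among finite cyclic groups \cite{gilmer, PS}, groups of odd order \cite{ditor}, and indecomposable groups \cite{cl-ind}, and finite $2$-groups are studied in \cite{cl-p, SW}. Del Corso and Dvornicich \cite{dd} and Del Corso \cite{dc} classify the finite and the finitely generated unit groups of integral domains and of torsion-free rings; see \cite{ds} for further results on finitely generated groups.

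For fields, Cohn \cite{cohn} showed that an abelian group $G$ embeds in some $K^\times$ exactly when its torsion subgroup is locally cyclic. The closest precedent for our work is a theorem of May \cite{may}: if such a group $G$ has an element of order $2$, then $G \times B$ is the multiplicative group of a field for some free abelian group $B$. This leaves open which groups occur without an added factor. The answer is known for divisible groups \cite{adler, CMN, oman}. Dicker \cite{dicker} gave a general criterion, but it postulates an auxiliary function on the group which encodes the addition. Even the indecomposable case has remained open \cite{cl-fields, cl-inf}.

Our main theorem solves Fuchs' problem for fields. We write groups multiplicatively. Let $t(G)$ be the torsion subgroup of $G$, let $G^n = \{g^n \mid g \in G\}$, and let $G^{p^\infty} = \bigcap_m G^{p^m}$. The {\bf rank} of $G$ is the dimension of $G \otimes \Q$. A prime $r$ is {\bf missing} from $G$ if $G$ has no element of order $r$.

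\begin{theorem}\label{main}
Let $G$ be an abelian group.
\begin{enumerate}
\item \label{main0} $G$ is the multiplicative group of a field of characteristic $0$ if and only if
\begin{enumerate}
\item $t(G)$ is locally cyclic and has an element of order $2$, \label{0a}
\item $G$ has infinite rank, and \label{0b}
\item for every prime $r$ missing from $G$, there is a prime $\ell \mid r-1$ such that $\ell$ is missing from $G$ or $G^\ell \neq G$. \label{0c}
\end{enumerate}
\item \label{mainp} $G$ is the multiplicative group of a field of characteristic $p>0$ if and only if
\begin{enumerate}
\item $t(G)$ is the union of a chain of cyclic groups whose orders have the form $p^n-1$, \label{pa}
\item the rank of $G^{p^\infty}$ is zero or infinite, and \label{pb}
\item $G = G^p$ or $|G/G^p| = |G|$. \label{pc}
\end{enumerate}
\end{enumerate}
\end{theorem}

\n For example, let $\C_n$ denote the cyclic group of order $n$. If $n$ is even, then $\C_n \times B$ is the multiplicative group of a field for \emph{every} torsion-free abelian group $B$ of infinite rank.

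To prove Theorem \ref{main}, we build a chain of fields whose multiplicative groups are compatibly embedded in $G$. At each stage we adjoin the roots that exist in $G$. This creates many other new elements, but we show that they contribute only a free direct factor (free over $\Z[1/p]$, for perfect fields of characteristic $p$), and we send that factor into a part of $G$ that has not yet been used. The general construction is in \S \ref{extsec}. We apply it in characteristic $p$ in \S \ref{charpsec}. In \S \ref{char0sec} we treat characteristic $0$, where one must also avoid creating roots of unity.

Chebolu and Lockridge conjectured that no infinite field has an indecomposable multiplicative group \cite[4.5]{cl-fields}. In \cite{cl-inf} they verified this for several classes of fields and left open whether the additive group $\widehat{\Z}_\ell$ of $\ell$-adic integers occurs. Theorem \ref{main} settles both points.

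\begin{corollary}\label{indec}
The group $\widehat{\Z}_\ell$ is the multiplicative group of a field if and only if the prime $\ell$ is odd. There are both countably infinite and uncountable fields with indecomposable multiplicative groups.
\end{corollary}

In \S \ref{domainsec}, we solve Fuchs' problem for integral domains. Here the substance lies in the case of infinite rank in characteristic $0$; for finitely generated groups the result is due to Del Corso \cite{dc}. Call a subgroup $H$ of $G$ {\bf saturated} if $G/H$ is torsion-free.

\begin{theorem}\label{domains}
An abelian group $G$ is the unit group of an integral domain of characteristic $p>0$ if and only if it satisfies condition {\rm (\ref{pa})} of Theorem \ref{main}. It is the unit group of an integral domain of characteristic $0$ if and only if it satisfies condition {\rm (\ref{0a})} and one of the following holds:
\begin{enumerate}
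\item $G$ has infinite rank; \label{dinf}
\item $t(G)$ has finite order $n$, and $G$ has a finitely generated saturated subgroup of rank at least $\varphi(n)/2-1$. \label{dfin}
\end{enumerate}
\end{theorem}

In \S \ref{ringsec}, we return to arbitrary commutative rings. A finite abelian $2$-group that is realizable in characteristic $0$ must have $\C_2$ or $\C_4$ as a summand \cite{cl-p}, because a fourth root of $-1$ produces a unit of infinite order. We show that when the rank leaves room for such units, the only remaining obstruction is the need for the element $-1$.

\begin{theorem}\label{rings}
Let $G$ be an abelian group whose rank is infinite and at least $|t(G)|$. Then $G$ is the unit group of a commutative ring of characteristic $0$ if and only if $G$ has an element of order $2$.
\end{theorem}

\n This applies to every countable group of infinite rank, whatever its torsion subgroup. Over arbitrary rings, we do not settle the problem for groups of finite rank; in particular, it remains open for finite $2$-groups.

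\section{Preliminaries}

Throughout, rings are commutative and unital, and groups other than Galois groups are abelian. The {\bf saturation} of a subgroup $H \leq G$ is the group of elements of $G$ having a positive power in $H$. For rings $A \subseteq B$, let $\rad(B/A)$ be the saturation of $A^\times$ in $B^\times$, and put
\[ Q(B/A) = B^\times/\rad(B/A). \]
We will use two standard facts about modules over a principal ideal domain. Submodules of free modules are free. The union of a continuous well-ordered chain of submodules is free if the first term and all successive quotients are free.

We begin with twisted group rings. If $R$ is a ring and $H$ is a group containing $R^\times$, put
\[ R * H = R \otimes_{\Z[R^\times]} \Z[H]. \]
This ring is graded by $H/R^\times$, any set of coset representatives is a basis for it over $R$, and $H$ is a subgroup of its unit group. A nonzero ring is {\bf connected} if its only idempotents are $0$ and $1$. The next proposition is the familiar argument for trivial units in group rings.

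\begin{proposition}\label{twisted}
Let $R$ be a reduced connected ring.
\begin{enumerate}
\item If every prime ideal of $R$ omits exactly one of $c_1, \dots, c_n \in R$, then one of the $c_i$ is a unit and the others are zero. \label{omit}
\item If $H/R^\times$ is torsion-free, then $(R*H)^\times = H$. If in addition $R$ is a domain, then so is $R*H$. \label{trivialunits}
\end{enumerate}
\end{proposition}
\begin{proof}
In (\ref{omit}), the open sets $c_i \neq 0$ partition the connected space $\operatorname{Spec} R$. Hence one $c_i$ is a unit and the others are nilpotent. For (\ref{trivialunits}), linearly order the group $H/R^\times$ and let $\mathfrak{p}$ be a prime ideal of $R$. Comparing highest and lowest terms shows that $(R*H)/\mathfrak{p}(R*H)$ is a domain whose units are homogeneous. Now apply (\ref{omit}) to the coefficients of a unit of $R*H$.
\end{proof}

The next proposition allows us to regard certain quotient groups as subgroups.

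\begin{proposition}\label{norm}
Let $A \subseteq B$ be rings, with $B$ free of finite rank $d$ over $A$. If $S$ is a saturated subgroup of $B^\times$ contained in $\rad(B/A)$, then $Q(B/A)$ embeds in $B^\times/S$.
\end{proposition}
\begin{proof}
Consider the homomorphism $B^\times \to B^\times/S$ given by $f \mapsto f^d/N_{B/A}(f)$. It kills $A^\times$ and has torsion-free target, so it kills $\rad(B/A)$. Conversely, if $f$ is in the kernel, then $f^d \in A^\times S$, and so $f \in \rad(B/A)$.
\end{proof}

When we say that a field contains all roots of unity, we mean all those in its algebraic closure. We need Kummer theory in the following form.

\begin{proposition}\label{kummer}
Let $E$ be a field containing all roots of unity, and let $L = E(S)$ be a separable algebraic extension with $S \subseteq \rad(L/E)$. Then elements of $\rad(L/E)$ lying in distinct cosets of $E^\times$ are linearly independent over $E$, and $\rad(L/E) = E^\times\cyclic{S}$.
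\end{proposition}
\begin{proof}
The extension is Galois. Each $f \in \rad(L/E)$ is an eigenvector for $\Gal(L/E)$ with character $\sigma \mapsto \sigma(f)/f$, and distinct cosets of $E^\times$ give distinct characters. This proves the independence. Since $\cyclic{S}$ spans $L$ over $E$, it must meet every coset.
\end{proof}

Now fix a separable algebraic extension $\Omega/E$. Let $\Lambda = \Z$; if $E$ is perfect of characteristic $p$, we also allow $\Lambda = \Z[1/p]$. The groups $Q(L/M)$, for intermediate fields $M \subseteq L$, are then $\Lambda$-modules. Call an intermediate field $M$ {\bf good} (in $\Omega$) if $Q(L/M)$ is a free $\Lambda$-module for every finite extension $L$ of $M$ in $\Omega$.

The following proposition supplies our free factors. Related freeness theorems were proved by May \cite{may} for infinite abelian extensions, and by Pottmeyer \cite{pott} for fields generated by the divisible hull of a finite rank group of algebraic numbers. We need to adjoin sets of radicals of arbitrary size, and to do so repeatedly.

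\begin{proposition}\label{layer}
Suppose $E$ is good and contains all roots of unity. If $S \subseteq \rad(\Omega/E)$ and $E' = E(S)$, then $Q(E'/E)$ is a free $\Lambda$-module and $E'$ is good.
\end{proposition}
\begin{proof}
Write $S = \{x_\beta \mid \beta < \alpha\}$ for an ordinal $\alpha$. For a finite extension $M$ of $E$ in $\Omega$ and $\gamma \leq \alpha$, put $M_\gamma = M(x_\beta \mid \beta<\gamma)$. We prove by induction on $\gamma$, for all $M$ at once, that $Q(M_\gamma/E)$ is free.

For $\gamma=0$ this is the hypothesis. For $\gamma = \beta+1$, apply the inductive hypothesis to $M(x_\beta)$, since $M_{\beta+1} = M(x_\beta)_\beta$. If $\gamma$ is a limit ordinal, then the modules $Q(M_\beta/E)$ with $\beta<\gamma$ form a continuous chain with union $Q(M_\gamma/E)$. By Proposition \ref{kummer},
\[ \rad(M_{\beta+1}/M_\beta) = M_\beta^\times \cyclic{x_\beta} = M_\beta^\times \rad(M_{\beta+1}/E), \]
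so the successive quotients of the chain are the modules $Q(M_{\beta+1}/M_\beta)$. By Proposition \ref{norm}, such a quotient embeds in $Q(M_{\beta+1}/E)$, which is free because $\beta+1<\gamma$. This completes the induction.

Every finite extension $L$ of $E'$ in $\Omega$, including $E'$ itself, has the form $M_\alpha$. Thus $Q(L/E)$ is free, and so is $Q(L/E')$ by Proposition \ref{norm}.
\end{proof}

\section{Extending a field inside a group}\label{extsec}

In this section, $G$ is an infinite group and $k$ is a field whose multiplicative group has been identified with a saturated subgroup of $G$. We assume that we are in one of the following cases, and we define a ring $\Lambda$ and a vector space $V$ accordingly.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}\hline
(I) & $\operatorname{char} k = 0$ & $\Lambda = \Z$ & $V = G \otimes \Q$ \\ \hline
(II) & $\operatorname{char} k = p$, \ $G = G^p$ & $\Lambda = \Z[1/p]$ & $V = G \otimes \Q$ \\ \hline
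(III) & $\operatorname{char} k = p$, \ $G \neq G^p$, \ $G^{p^\infty} \subseteq k^\times$ & $\Lambda = \Z$ & $V = G/G^p$ \\ \hline
\end{tabular}
\end{center}
In case (I), conditions that mention $p$ are to be ignored. In the other cases $G$ has no $p$-torsion, since $t(G) \subseteq k^\times$. In case (II), $G$ is a $\Lambda$-module and $k$ is perfect. Write $[S]$ for the span in $V$ of a subset $S \subseteq G$. A subset of $G$ is {\bf independent over} a subgroup $H$ if its elements give a linearly independent family in $V/[H]$. Our goal is the following theorem.

\begin{theorem}\label{extension}
If $\dim V/[k^\times] = |G|$, then there is a field $K \supseteq k$ and an isomorphism $K^\times \cong G$ which is the identity on $k^\times$.
\end{theorem}

We first explain how to place a free factor inside $G$.

\begin{proposition}\label{place}
Let $K \supseteq k$ be a field, perfect in case {\rm (II)}. Let $H$ be a common subgroup of $K^\times$ and $G$ such that $K^\times/H$ is a free $\Lambda$-module and $G/H$ has no $p$-torsion. Let $X \subseteq G$ be independent over $H$, with $|X| \geq |K|$. Then the identity of $H$ extends to an embedding of $K^\times$ in $G$ for which $G/K^\times$ has no $p$-torsion and $[K^\times] \subseteq [H \cup X]$.
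\end{proposition}
\begin{proof}
Write $K^\times = H \times B$ with $B$ free over $\Lambda$, and send a basis of $B$ bijectively to a subset $Y$ of $X$. In cases (I) and (II) the resulting map is injective because $Y$ is independent in $(G/H) \otimes \Q$. In case (II) its image is a $\Lambda$-submodule, so the quotient has no $p$-torsion.

In case (III), suppose $g^p = h\prod_{y \in Y} y^{n_y}$ with $g \in G$ and $h \in H$. By independence, $p$ divides every $n_y$. Since $G/H$ has no $p$-torsion, it follows that $g \in H\prod y^{n_y/p}$. Hence $G/H\cyclic{Y}$ has no $p$-torsion. Taking $g=1$, we see that a relation $\prod y^{n_y} \in H$ can be divided by $p$ indefinitely, so it is trivial. Thus the map is injective.
\end{proof}

Let $k_s$ be a separable closure of $k$. For a $k$-algebra $K$, put $\wt{K} = K \otimes_k k_s$. We will enlarge $k$ by two kinds of extensions. The first is transcendental.

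\begin{proposition}\label{trans}
Let $g \in G \setminus k^\times$. In case {\rm (I)}, put $H = k^\times\cyclic{g}$; otherwise, put
\[ H = \{h \in G \mid h^{p^m} \in k^\times\cyclic{g} \text{ for some } m \geq 0\}. \]
Let $K$ be the field of fractions of $k*H$. Then $K^\times/H$ is a free $\Lambda$-module and $E = \wt{K}$ is a field. Moreover, $E$ is good in $\Omega$, the smallest algebraic extension of $E$ closed under taking $n$th roots for all $n$ invertible in $k$.
\end{proposition}
\begin{proof}
The group $H/k^\times$ is isomorphic to $\Z$ or $\Z[1/p]$. Thus $K$ is a rational function field $k(y)$ or the union of a chain of such fields, and $E$ is a field. The extension $\Omega/E$ is Galois. Each finite subextension lies in a tower of cyclic Kummer extensions, so it has degree prime to $p$. Let $L$ be a finite extension of $E$ in $\Omega$.

Suppose $H/k^\times \cong \Z$, so that $\Lambda = \Z$ and $K = k(y)$. Then $K^\times/H$ is free by unique factorization. Since $L$ is separable over $k_s(y)$, its field of constants is $k_s$. Hence $L^\times/k_s^\times$ embeds in the free group of divisors of $L$, and $Q(L/E)$ is free by Proposition \ref{norm}.

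In case (II), $K$ is the perfect closure of $k(g)$, and $L$ is the perfect closure of a function field $L_0$ over $k_s$. The modules
\[ K^\times/H \cong \bigl(k(g)^\times/k^\times\cyclic{g}\bigr) \otimes \Lambda \quad \text{and} \quad L^\times/k_s^\times \cong (L_0^\times/k_s^\times) \otimes \Lambda \]
are free, and we conclude in the same way.

There remains case (III) with $H/k^\times \cong \Z[1/p]$. Here $H = \bigcup_{m \geq 0} k^\times\cyclic{y_m}$, where $y_m = h_m y_{m+1}^p$ and $h_m \in k^\times$. We proceed in four steps.

\smallskip
\n \emph{Step 1: Laurent series.} Since $Q(L/E) \subseteq Q(L'/E)$ for $L \subseteq L'$, we are free to enlarge $L$. So assume that $L/E$ is Galois, of degree $d$ prime to $p$. As $E$ is purely inseparable over $k_s(y_0)$, we have $L = L_0E$, where $L_0/k_s(y_0)$ is Galois of degree $d$. A completion of $L_0$ above $y_0=0$ has degree dividing $d$ over $k_s((y_0))$, so it is totally and tamely ramified. Hence $L_0$ embeds in $k_s((t_0))$, where $t_0^d = y_0$.

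Choose $c_m \in k_s$ with $c_m^d = h_m$, and embed $k_s((t_m))$ in $k_s((t_{m+1}))$ by $t_m = c_mt_{m+1}^p$. Setting $y_m = t_m^d$ embeds $E$, and therefore $L$, in the union of these Laurent series fields. Now replace $L_0$ and $L$ by $L_0(t_0)$ and $L(t_0)$. Then $L$ contains $t_m^d$ and $t_m^{p^m}$, so it contains every $t_m$. It is still purely inseparable over $L_0$.

Let $W = \bigcup_m k_s^\times\cyclic{t_m}$ be the group of monomials, and let $P$ be the group of elements of $L$ whose series have lowest term $1$. Then $L^\times = W \times P$, and $P$ is torsion-free. We have $K^\times \cap W = H$ and $W \subseteq \rad(L/E)$. So $K^\times/H$ embeds in $P$, as does $Q(L/E)$ by Proposition \ref{norm}. It therefore suffices to prove that $P$ is free.

\smallskip
\n \emph{Step 2: we have $W^{p^\infty} \subseteq k_s^\times$.} Otherwise, after taking a power, we find $cy_0^n \in W^{p^\infty}$ with $c \in k_s^\times$ and $n \neq 0$. Write $y_0 = \eta_jy_j^{p^j}$ with $\eta_j \in k^\times$. Then $c\eta_j^n$ is a $p^j$th power in $W$, hence in $k_s$, and hence in $k(c)$ by separability. Let $N$ be the norm from $k(c)$ to $k$, and let $e = [k(c):k]$. It follows that $N(c)\eta_j^{ne}$ is a $p^j$th power in $k$, so $N(c)y_0^{ne}$ is a $p^j$th power in $H$. As this holds for all $j$, we obtain $N(c)y_0^{ne} \in G^{p^\infty} \subseteq k^\times$, a contradiction.

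For $1 \neq f \in P$, let $\delta(f) \in W \setminus k_s^\times$ be the lowest term of $f-1$. Then $\delta(f^p) = \delta(f)^p$, and we have just shown that $\delta(f) \notin W^{p^\infty}$.

\smallskip
\n \emph{Step 3: divisors.} Let $q \in k_s[t_0]$ be irreducible with constant term $1$. Since $k_s(t_m)/k_s(t_0)$ is purely inseparable, $q = q_m^{e_m}$, where $q_m \in k_s[t_m]$ is irreducible with constant term $1$ and $e_m$ is a power of $p$. We have $\delta(q) = \delta(q_m)^{e_m}$, so the $e_m$ are bounded by Step 2. Thus the unique extension of the $q$-adic valuation to $\bigcup_m k_s(t_m)$ is discrete, as are its finitely many extensions to $L$. As $q$ varies, these valuations define a homomorphism from $P$ to a direct sum of infinite cyclic groups. Its image is free, so it suffices to show that its kernel $U$ is free.

Put $U_0 = U \cap L_0$. An element of $U_0$ is determined by its divisor on $L_0$, and this divisor is supported on the finitely many places above $t_0 = 0, \infty$. Hence $U_0$ has a finite basis $u_1, \dots, u_s$. The quotient $U/U_0$ is a $p$-group. If its exponent is finite, then a power map embeds $U$ in $U_0$, and we are done.

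\smallskip
\n \emph{Step 4: the exponent of $U/U_0$ is finite.} For $a \in \Z^s$, write $u^a = \prod u_i^{a_i}$. Since we are in characteristic $p$, the map $a \mapsto u^a$ extends to a continuous homomorphism from $\widehat{\Z}_p^{\,s}$ to $1 + t_0k_s[[t_0]]$, with the $t_0$-adic topology.

We claim that $u^a \neq 1$ if $a \in \widehat{\Z}_p^{\,s}$ is not divisible by $p$. Suppose $u^a = 1$, and choose $b \in \Z^s$ with $b \equiv a \pmod p$. Then $u^b = f^p$, where $f = u^{(b-a)/p}$. The extension $k_s((t_0))/k_s(t_0)$ is separable, so $f$ is both separable and purely inseparable over $L_0$. Thus $f \in L_0$, and then $f \in U_0$. This forces $p \mid b$, which proves the claim.

If the exponent of $U/U_0$ is infinite, then for each $j \geq 1$ there is an $f_j \in U$ of order $p^j$ modulo $U_0$. Write $f_j^{p^j} = u^{a(j)}$. As $U$ is torsion-free, $a(j)$ is not divisible by $p$. By compactness, a subsequence of the $a(j)$ converges to some $a$ which is not divisible by $p$. Then $u^a \neq 1$, so for all large $j$ in this subsequence the lowest term of $u^a - 1$ equals $\delta(u^{a(j)}) = \delta(f_j)^{p^j}$. This contradicts Step 2.
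\end{proof}

The second kind of extension adjoins the roots that are present in $G$.

\begin{proposition}\label{radical}
Let $K \supseteq k$ be a field such that $\wt{K}$ is a field. Suppose that $k^\times \subseteq K^\times \subseteq G$ and that $G/K^\times$ has no $p$-torsion. Let $H$ be the saturation of $K^\times$ in $G$, and put $L = K*H$. Then $L$ and $\wt{L}$ are fields, $\wt{L}$ is generated over $\wt{K}$ by $n$th roots for integers $n$ invertible in $k$, and $L^\times/H$ embeds in $Q(\wt{L}/\wt{K})$. Moreover, $[H] = [K^\times]$.
\end{proposition}
\begin{proof}
The orders of the elements of $H/K^\times$ are invertible in $k$, which gives the last statement. Since divisible groups are injective, the inclusion of $K^\times$ extends to a homomorphism $\phi$ from $H$ to the multiplicative group of an algebraic closure of $\wt{K}$.

We claim that $\phi(h) \in \wt{K}$ only if $h \in K^\times$. Suppose $\phi(h) \in \wt{K}$ and $h^n \in K^\times$. Then $\sigma \mapsto \sigma(\phi(h))/\phi(h)$ is a continuous cocycle on $\Gal(\wt{K}/K) = \Gal(k_s/k)$ whose values are roots of unity, and so lie in $k_s^\times$. By Hilbert's Theorem 90, $\phi(h) = cf$ with $c \in k_s^\times$ and $f \in K^\times$. Thus $(h/f)^n = c^n \in K^\times \cap k_s^\times = k^\times$. Since $k^\times$ is saturated in $G$, we get $h/f \in k^\times$, proving the claim.

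By the claim and Proposition \ref{kummer}, $\phi$ takes coset representatives for $H/K^\times$ to linearly independent elements over $\wt{K}$. So $\phi$ identifies $\wt{L} = \wt{K} \otimes_K L$ with the field $\wt{K}(\phi(H))$. Its subring $L$ is algebraic over $K$, and is therefore a field. Finally, Proposition \ref{kummer} gives $\rad(\wt{L}/\wt{K}) = \wt{K}^\times H$, and comparing coordinates with respect to the coset representatives gives $L^\times \cap \wt{K}^\times H = H$.
\end{proof}

Combining the two constructions, we can capture any one element of $G$.

\begin{proposition}\label{onestep}
Let $g \in G$, and let $X \subseteq G$ be independent over $k^\times$ with $|X| = |G|$. Then there is a field $K \supseteq k$ and an embedding of $K^\times$ in $G$, extending that of $k^\times$, such that $K^\times$ is saturated, $g \in K^\times$, and $[K^\times]$ is contained in the span of $[k^\times \cup X]$ and one further vector.
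\end{proposition}
\begin{proof}
We may assume $g \notin k^\times$. Let $H$ and $\Omega$ be as in Proposition \ref{trans}, and let $K_0$ be the field of fractions of $k*H$. Since $H/k^\times$ is a subgroup of $\Q$, the space $[H]/[k^\times]$ has dimension at most one. After discarding at most one element, we may assume $X$ is independent over $H$. Partition $X$ into sets $X_0, X_1, \dots$ of cardinality $|G|$.

We construct fields $K_0 \subseteq K_1 \subseteq \cdots$ of cardinality at most $|G|$, with compatible embeddings of the $K_n^\times$ in $G$, such that
\begin{enumerate}
\item $\wt{K}_n$ is a good subfield of $\Omega$,
\item $G/K_n^\times$ has no $p$-torsion, and
\item $[K_n^\times] \subseteq [H \cup X_0 \cup \dots \cup X_n]$.
\end{enumerate}
For $n=0$, use Propositions \ref{trans} and \ref{place}. Given $K_n$, let $H_n$ be the saturation of $K_n^\times$ in $G$, and put $K_{n+1} = K_n * H_n$. By Proposition \ref{radical}, this is a field, and $\wt{K}_{n+1}$ may be identified with a subfield of $\Omega$ generated by radicals over $\wt{K}_n$. In case (II), $K_{n+1}$ is perfect, being algebraic over the perfect field $K_0$. By Proposition \ref{layer}, $\wt{K}_{n+1}$ is good and $Q(\wt{K}_{n+1}/\wt{K}_n)$ is free over $\Lambda$. Hence so is its submodule $K_{n+1}^\times/H_n$. Since $[H_n] = [K_n^\times]$, the set $X_{n+1}$ is independent over $H_n$, and Proposition \ref{place} provides the next embedding.

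Put $K = \bigcup K_n$. Then $K^\times = \bigcup H_n$ is saturated, and the other assertions hold by construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
Let $\kappa = |G|$ and write $G = \{g_\alpha \mid \alpha<\kappa\}$. Choose a set of cardinality $\kappa$ that is independent over $k^\times$, and partition it into sets $X_\alpha$ ($\alpha<\kappa$), each of cardinality $\kappa$. We construct a chain of fields $k_\alpha$ ($\alpha \leq \kappa$), starting with $k_0 = k$, whose multiplicative groups are compatibly embedded as saturated subgroups of $G$. We require that $[k_\alpha^\times]$ lie in the span of $[k^\times \cup \bigcup_{\beta<\alpha} X_\beta]$ and at most $|\alpha|$ further vectors.

At limit ordinals, take unions. Given $k_\alpha$ with $\alpha<\kappa$, we have $|\alpha|<\kappa$, so the image of $X_\alpha$ in $V/[k_\alpha^\times]$ spans a space of dimension $\kappa$. Hence $X_\alpha$ has a subset of cardinality $\kappa$ that is independent over $k_\alpha^\times$. The pair $(G, k_\alpha)$ falls under the same case as $(G,k)$, so we may apply Proposition \ref{onestep} with ground field $k_\alpha$ to obtain $k_{\alpha+1}$ with $g_\alpha \in k_{\alpha+1}^\times$. Then $k_\kappa^\times = G$.
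\end{proof}

\section{Fields of characteristic $p$}\label{charpsec}

We now prove Theorem \ref{main} (\ref{mainp}). Condition (\ref{pa}) says precisely that $t(G) \cong F^\times$ for an algebraic extension $F$ of $\F_p$. Indeed, $p^m-1$ divides $p^n-1$ exactly when $m$ divides $n$, and a locally cyclic torsion group is determined by the orders of its elements.

\begin{proposition}
If $K$ is a field of characteristic $p$, then $G = K^\times$ satisfies {\rm (\ref{pa})}, {\rm (\ref{pb})} and {\rm (\ref{pc})}.
\end{proposition}
\begin{proof}
We have $t(G) = F^\times$, where $F$ is the algebraic closure of $\F_p$ in $K$. The group $G^{p^\infty}$ is the multiplicative group of the subfield $\bigcap_m K^{p^m}$. Either this subfield is algebraic over $\F_p$, or it contains a copy of $\F_p(y)$, whose multiplicative group has infinite rank. This gives (\ref{pb}).

Finally, suppose $x \in K \setminus K^p$. Since $1$ and $x$ are linearly independent over $K^p$, the elements $x+c$ with $c \in K^p$ lie in distinct cosets of $G^p$. Hence $|G/G^p| \geq |K^p| = |K|$, which gives (\ref{pc}).
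\end{proof}

\begin{proposition}
A group $G$ satisfying {\rm (\ref{pa})}, {\rm (\ref{pb})} and {\rm (\ref{pc})} is the multiplicative group of a field of characteristic $p$.
\end{proposition}
\begin{proof}
Identify $t(G)$ with $F^\times$, and put $G_0 = G^{p^\infty}$. Since $G$ has no $p$-torsion, $g^p \in G_0$ implies $g \in G_0$. The same holds with any other prime in place of $p$, because $G/G^{p^m}$ is a $p$-group. Thus $G_0$ is saturated in $G$, and $G_0 = G_0^p$.

If $G_0$ has rank zero, then $G_0 = F^\times$. Otherwise its rank is infinite, and equals $|G_0|$ because $F$ is countable; then case (II) of Theorem \ref{extension} applies to $G_0$ and $F$. Either way, $G_0 = k^\times$ for a field $k$ of characteristic $p$. If $G = G^p$, we are done. If not, then $G$ is infinite, $[k^\times] = 0$ in $V = G/G^p$, and $\dim V = |G|$ by (\ref{pc}). Now apply case (III) of Theorem \ref{extension}.
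\end{proof}

The following example proves Corollary \ref{indec}.

\begin{ex}[The $\ell$-adic integers]
A field with torsion-free multiplicative group has characteristic $2$. The group $G = \widehat{\Z}_2$ has $|G/G^2| = 2$, so it violates (\ref{pc}). If $\ell$ is odd, let $G$ be any saturated subgroup of $\widehat{\Z}_\ell$ of infinite rank; it may be countable, or it may be all of $\widehat{\Z}_\ell$. Then $G$ is torsion-free and $G = G^2$, so $G$ is the multiplicative group of a perfect field of characteristic $2$. It is indecomposable, since $|G/G^\ell| \leq \ell$ and $G$ has no nontrivial $\ell$-divisible subgroup.
\end{ex}

\section{Fields of characteristic 0}\label{char0sec}

Let $\zeta_n$ denote a primitive $n$th root of unity. We start with the necessity of the conditions in Theorem \ref{main} (\ref{main0}).

\begin{proposition}\label{nec0}
If $K$ is a field of characteristic $0$, then $G = K^\times$ satisfies {\rm (\ref{0a})}, {\rm (\ref{0b})} and {\rm (\ref{0c})}.
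\end{proposition}
\begin{proof}
The first two conditions hold because finite subgroups of $G$ are cyclic and $\Q^\times \subseteq G$. If $r$ is missing, then $K(\zeta_r)/K$ is a nontrivial cyclic extension of degree dividing $r-1$. Hence $K$ has a cyclic extension of some prime degree $\ell \mid r-1$. If $\ell$ is not missing, then this extension is generated by an $\ell$th root, so $G^\ell \neq G$.
\end{proof}

For the converse, we need a field $k$ to which Theorem \ref{extension} applies. We will find it among the algebraic extensions of $\Q$, using the following theorem of Iwasawa (a proof is also recalled in \cite[\S 3]{pott}).

\begin{theorem}[\cite{iwasawa}]\label{iwa}
Let $M$ be a number field, and let $\mu$ be the group of all complex roots of unity. Then $M(\mu)^\times/\mu$ is a free abelian group.
\end{theorem}

For the next two propositions, let $G$ satisfy (\ref{0a}) and (\ref{0b}). Identify $T = t(G)$ with a subgroup of $\mu$, and put $k_0 = \Q(T)$. Since $-1 \in T$, we have $t(k_0^\times) = T$. Every missing prime is odd and is unramified in $k_0$. By Theorem \ref{iwa}, $K^\times/t(K^\times)$ is free for every finite extension $K$ of $k_0$.

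With a view to \S \ref{domainsec}, we treat fields and their rings of integers $\OO_K$ together. Let $U(K)$ stand either for $K^\times$ throughout or for $\OO_K^\times$ throughout.

\begin{proposition}\label{simple}
Let $K$ be a finite extension of $k_0$, and suppose that $U(K)$ is embedded in $G$ by a map which is the identity on $T$. Let $g \in G \setminus U(K)$ satisfy $g^\ell = a \in U(K)$, where $\ell$ is prime, and let $L = K(x)$ with $x^\ell = a$. Then $[L:K] = \ell$, and $x \mapsto g$ identifies $U(K)\cyclic{x}$ with $U(K)\cyclic{g}$. If $\zeta_r \notin L$ for every missing prime $r$, then $U(L)/U(K)\cyclic{x}$ is free.
\end{proposition}
\begin{proof}
If $\pm a = b^\ell$ with $b \in K$, then $b \in U(K)$ and $g/b \in T$, contradicting $g \notin U(K)$. So neither $a$ nor $-a$ is an $\ell$th power in $K$. The first two statements follow, and $N_{L/K}(x) = \pm a$ is not an $\ell$th power in $K$.

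We show that $B = K^\times\cyclic{x}$ is saturated in $L^\times$. Let $f \in L^\times$ satisfy $f^r \in B$, with $r$ prime. Suppose first that $r \neq \ell$. Then $f^{\ell r} \in K$, so $f^{\ell^2}/N_{L/K}(f^\ell)$ is an $r$th root of unity in $L$. By hypothesis it lies in $T$. Thus $f^{\ell^2}$ and $f^r$ both lie in $B$, and so does $f$.

Now suppose $r = \ell$, and write $f^\ell = bx^i$ with $b \in K^\times$ and $0 \leq i < \ell$. Taking norms shows that $i=0$. The degree of $K(\zeta_\ell)/K$ is prime to $\ell$, so Kummer theory for $L(\zeta_\ell)/K(\zeta_\ell)$ gives $f/x^j \in K(\zeta_\ell) \cap L = K$ for some $j$. Again $f \in B$.

Hence $\rad(L/K) = B$. Since $U(L) \cap B = U(K)\cyclic{x}$, the group $U(L)/U(K)\cyclic{x}$ embeds in $Q(L/K)$. This in turn embeds in the free group $L^\times/t(L^\times)$ by Proposition \ref{norm}.
\end{proof}

\begin{proposition}\label{arith}
Let $G$ satisfy {\rm (\ref{0a})} and {\rm (\ref{0b})}.
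\begin{enumerate}
\item There is an algebraic extension $k$ of $\Q$ such that $\OO_k^\times$ embeds as a saturated subgroup of $G$. \label{arithO}
\item If $G$ also satisfies {\rm (\ref{0c})}, then there is an algebraic extension $k$ of $\Q$ such that $k^\times$ embeds as a saturated subgroup of $G$, with $G/k^\times$ of infinite rank. \label{arithK}
\end{enumerate}
\end{proposition}
\begin{proof}
Take $U(K) = \OO_K^\times$ in (\ref{arithO}) and $U(K) = K^\times$ in (\ref{arithK}). In (\ref{arithK}), choose for each missing prime $r$ a prime $\ell(r)$ as in (\ref{0c}), and let $M_r$ be the subfield of $\Q(\zeta_r)$ of degree $\ell(r)$. Let $\Sigma$ be the set of missing primes $r$ for which $\ell(r)$ is not missing, so that $G^{\ell(r)} \neq G$ for $r \in \Sigma$. In (\ref{arithO}), let $\Sigma$ be empty.

The complement of a proper subgroup generates $G$, so it is not contained in a subgroup of finite rank. We may therefore choose, one element at a time, a family which is independent in $G \otimes \Q$ and consists of elements $b_r \notin G^{\ell(r)}$ for $r \in \Sigma$, together with countably infinite sets $Y, X_0, X_1, \dots$. Let $G_1$ be the saturation of the subgroup generated by this family. It is countable; fix an enumeration of it.

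\smallskip
\n \emph{The first embedding.} Since $U(k_0)/T$ is free, there is an embedding $\iota_0$ of $U(k_0)$ in $T \times \cyclic{X_0}$ which is the identity on $T$. We will adjust $\iota_0$ using Gauss sums.

For $r \in \Sigma$, let $\chi$ be a Dirichlet character modulo $r$ of order $\ell = \ell(r)$, and put $\tau_r = \sum_{j=1}^{r-1} \chi(j)\zeta_r^j$. Then $\tau_r \in M_r(\zeta_\ell)$ and $a_r = \tau_r^\ell \in \Q(\zeta_\ell) \subseteq k_0$. Also $\tau_r\overline{\tau}_r = r$, and both factors are divisible by $1-\zeta_r$, because $\sum \chi(j) = 0$. Let $v_r$ extend the $r$-adic valuation to $k_0$; it has value group $\Z$, with $v_r(r) = 1$. The facts just listed give
\[ 0 < v_r(a_r) < \ell(r), \qquad v_{r'}(a_r) = 0 \quad (r' \in \Sigma,\ r' \neq r). \]
Let $\Sigma'$ be the set of $r \in \Sigma$ with $\iota_0(a_r) \in G^{\ell(r)}$, and define
\[ \iota(f) = \iota_0(f) \prod_{r \in \Sigma'} b_r^{v_r(f)}. \]
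The product is finite, and $\iota$ is an embedding which is the identity on $T$. We use $\iota$ to identify $U(k_0)$ with a subgroup of $G$. By construction,
\begin{equation}\label{notpower}
a_r \notin G^{\ell(r)} \quad \text{for all } r \in \Sigma. \tag{$*$}
\end{equation}

\smallskip
\n \emph{The induction.} We construct finite extensions $k_0 \subseteq k_1 \subseteq \cdots$ and compatible embeddings of the $U(k_n)$ in $G$, with $U(k_n)$ inside the saturation of the group generated by the $b_r$ and $X_0, \dots, X_n$. For every missing prime $r$ we maintain the following property, which holds for $k_0$ and implies that $\zeta_r \notin k_n$:
\begin{itemize}
\item in (\ref{arithO}), some valuation of $k_n$ above $r$ has odd ramification index over $\Q$;
\item in (\ref{arithK}), $M_r \not\subseteq k_n$.
\end{itemize}
If $U(k_n)$ is saturated, put $k_{n+1} = k_n$. Otherwise, let $g$ be the first element of $G_1$ that has prime order, say $\ell$, modulo $U(k_n)$. Put $a = g^\ell$ and $k_{n+1} = k_n(x)$, where $x^\ell = a$. This extension has degree $\ell$ by Proposition \ref{simple}.

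In (\ref{arithO}), consider the extensions to $k_{n+1}$ of the given discrete valuation. If $\ell$ is odd, the identity $\sum e_if_i = \ell$ shows that one of them has odd ramification index. If $\ell = 2$, they are all unramified, as $a$ is a unit and $r$ is odd.

In (\ref{arithK}), suppose $M_r \subseteq k_{n+1}$. Then $k_{n+1} = k_nM_r$ is cyclic over $k_n$, and $\ell = \ell(r)$. Being normal over $k_n$, the field $k_{n+1}$ contains $\zeta_\ell$, and comparing degrees shows that $\zeta_\ell \in k_n$. Hence $r \in \Sigma$ and $\tau_r \in k_{n+1}$. By Kummer theory, $\tau_r = bx^j$ for some $b \in k_n^\times$ and some $j$. Therefore $a_r = b^\ell a^j = (bg^j)^\ell$ in $G$, contradicting (\ref{notpower}).

The property thus passes to $k_{n+1}$. By Proposition \ref{simple}, $U(k_{n+1})$ is the direct product of $U(k_n)\cyclic{x}$ and a countable free group. Embed it in $G$ by sending $x$ to $g$ and a basis of the free factor injectively into $X_{n+1}$.

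Finally, put $k = \bigcup k_n$. An element of $G$ of prime order modulo $U(k)$ would lie in $G_1$ and would be eligible at every sufficiently late stage. Since it has only finitely many predecessors, it would eventually have been chosen. So $U(k)$ is saturated. The infinite set $Y$ remains independent modulo $U(k)$.
\end{proof}

If $G$ satisfies (\ref{0a}), (\ref{0b}) and (\ref{0c}), take $k$ as in Proposition \ref{arith} (\ref{arithK}). Since $k$ is countable and $G/k^\times$ is torsion-free of infinite rank, that rank equals $|G|$. Case (I) of Theorem \ref{extension} now gives a field with multiplicative group $G$. This completes the proof of Theorem \ref{main}.

\begin{ex}[Two extreme cases]
Suppose $G$ satisfies (\ref{0a}) and (\ref{0b}). If $G \neq G^2$, as happens whenever the $2$-part of $t(G)$ is finite, then (\ref{0c}) holds with $\ell = 2$. If instead $G$ is divisible, then the smallest missing prime would violate (\ref{0c}). So we recover the known fact (see \cite{CMN, oman}) that the divisible multiplicative groups in characteristic $0$ are the products of $\Q/\Z$ with a rational vector space of infinite dimension.
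\end{ex}

\section{Integral domains}\label{domainsec}

By Proposition \ref{twisted}, to realize $G$ by a domain it is enough to realize a saturated subgroup of $G$ by a domain $R$, and then to form $R*G$. With Proposition \ref{arith} in hand, the classification follows quickly.

\begin{proof}[Proof of Theorem \ref{domains}]
In a domain $D$ of characteristic $p$, the elements algebraic over $\F_p$ form a field $F$, and $t(D^\times) = F^\times$. Conversely, if $t(G) = F^\times$, then $F*G$ is a domain with unit group $G$.

Let $D$ be a domain of characteristic $0$ with $D^\times = G$. Then (\ref{0a}) holds. Suppose $G$ has finite rank, and let $A$ be the integral closure of $\Z$ in $D$. Every finitely generated subring of $A$ is an order in a number field. If that field has degree $d$, then Dirichlet's Unit Theorem gives $\rank G \geq d/2-1$. These degrees are therefore bounded, so $A$ is itself an order, and $A^\times$ is finitely generated. It is saturated in $G$, since a unit of $D$ with a power in $A^\times$ is integral over $\Z$, as is its inverse. In particular, $t(G)$ has finite order $n$. As $\Z[\zeta_n] \subseteq A$, the rank of $A^\times$ is at least $\varphi(n)/2-1$. This proves (\ref{dfin}).

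Conversely, suppose $G$ satisfies (\ref{0a}). Under (\ref{dinf}), Proposition \ref{arith} (\ref{arithO}) gives a saturated subgroup of the form $\OO_k^\times$. Under (\ref{dfin}), a suitable direct factor of the given subgroup is saturated in $G$ and isomorphic to $\Z[\zeta_n]^\times$. In both cases, Proposition \ref{twisted} finishes the proof.
\end{proof}

\begin{ex}[A group realized by a domain but not by a field]
Let $G$ be the product of the quasicyclic group $\C_{2^\infty}$ with a rational vector space of infinite dimension. Then $G$ is the unit group of a domain of characteristic $0$. It violates (\ref{0c}) at $r=3$. It also violates (\ref{pa}) for every $p$, since $\C_{2^\infty}$ is not the multiplicative group of a field \cite{cl-fields}.
\end{ex}

\section{Rings of characteristic 0}\label{ringsec}

To handle arbitrary torsion subgroups, we adjoin roots formally and allow zero divisors. Let $\mathcal{R}$ be the class of reduced connected rings that are torsion-free and integral over $\Z$. This class is closed under unions of chains. If $R \in \mathcal{R}$, then $R$ embeds in the reduced integral $\Q$-algebra $R \otimes \Q$, so the homomorphisms $R \to \overline{\Q}$ separate the elements of $R$.

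The next proposition takes the place of Kummer theory. Its proof adapts Higman's argument for torsion units in integral group rings \cite{higman}. We use the standard consequence of Kronecker's theorem that an average of roots of unity which is an algebraic integer is zero, unless the roots of unity are all equal.

\begin{proposition}\label{ringkummer}
Let $R \in \mathcal{R}$, $a \in R^\times$ and $n \geq 1$, and put $L = R[x]/(x^n-a)$. Then $L \in \mathcal{R}$ and $\rad(L/R) = R^\times\cyclic{x}$.
\end{proposition}
\begin{proof}
Clearly $L$ is torsion-free and integral over $\Z$. Given $s \colon R \to \overline{\Q}$, choose $\xi$ with $\xi^n = s(a)$, and extend $s$ to homomorphisms $s_j \colon L \to \overline{\Q}$ by $s_j(x) = \zeta_n^j\xi$. For $u = \sum_{i=0}^{n-1} c_ix^i$ with $c_i \in R$, we have
\[ s(c_i)\,\xi^i = \frac{1}{n}\sum_{j=0}^{n-1} \zeta_n^{-ij}s_j(u). \]
If $u$ is nilpotent, then every $s(c_i)$ vanishes, so $u=0$. If $u$ is idempotent, then the algebraic integer $s(c_0)$ is an average of zeros and ones, so the $s_j(u)$ are all equal. Then $s(c_i) = 0$ for all $s$ and all $i>0$, and so $u \in R$. This proves that $L \in \mathcal{R}$.

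Let $u \in \rad(L/R)$. Then $s_0(u)$ is an algebraic unit, and the ratios $s_j(u)/s_0(u)$ are roots of unity. So $s(c_i)\xi^i/s_0(u)$ is an algebraic integer and an average of roots of unity. It therefore vanishes unless $s_j(u) = \zeta_n^{ij}s_0(u)$ for all $j$, and this can happen for at most one $i$. Since $s$ was arbitrary, $c_ic_{i'} = 0$ for $i \neq i'$. As $u$ is a unit, the $c_i$ generate the unit ideal of $R$. Thus every prime ideal omits exactly one $c_i$, and $u \in R^\times\cyclic{x}$ by Proposition \ref{twisted} (\ref{omit}).
\end{proof}

A {\bf finite radical extension} of $R \in \mathcal{R}$ is a ring obtained from $R$ by finitely many steps of the kind in Proposition \ref{ringkummer}. Call $R$ {\bf good} if $Q(L/R)$ is a free abelian group for every finite radical extension $L$ of $R$. The ring $\Z$ is good: its finite radical extensions are orders in products of number fields, and so have finitely generated unit groups.

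\begin{proposition}\label{ringlayer}
Let $R \in \mathcal{R}$ be good, let $H \supseteq R^\times$ be a group with $H/R^\times$ torsion, and put $R' = R*H$. Then $R'$ is a good ring in $\mathcal{R}$, and $(R')^\times/H$ is free.
\end{proposition}
\begin{proof}
We follow the proof of Proposition \ref{layer}. Write $H = \{h_\beta \mid \beta<\alpha\}$. Consider pairs $(J,M)$, where $R^\times \subseteq J \subseteq H$ is a subgroup with $J/R^\times$ finite, and $M$ is a finite radical extension of $R*J$. For $\gamma \leq \alpha$, put
\[ J_\gamma = J\cyclic{h_\beta \mid \beta<\gamma}, \qquad M_\gamma = M \otimes_{R*J} (R*J_\gamma). \]
The ring $R*J$, and hence $M$, is a finite radical extension of $R$. The $M_\gamma$ form a continuous chain, and $M_{\beta+1} = M_\beta[x]/(x^n - h_\beta^n)$, where $x = h_\beta$ and $n$ is the order of $h_\beta$ modulo $J_\beta$. By Proposition \ref{ringkummer}, every $M_\gamma$ lies in $\mathcal{R}$, and
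\begin{equation}\label{radeq}
\rad(M_{\beta+1}/M_\beta) = M_\beta^\times\cyclic{h_\beta} = M_\beta^\times\rad(M_{\beta+1}/R). \tag{$**$}
\end{equation}

We show by induction on $\gamma$, for all pairs at once, that $Q(M_\gamma/R)$ is free. For $\gamma = 0$, this holds because $R$ is good. For $\gamma = \beta+1$, put $J' = J\cyclic{h_\beta}$ and $M' = M \otimes_{R*J} (R*J')$; then $(J',M')$ is a pair with $M'_\beta = M_{\beta+1}$. If $\gamma$ is a limit ordinal, then $Q(M_\gamma/R)$ is the union of the continuous chain of groups $Q(M_\beta/R)$. By (\ref{radeq}), the successive quotients are the groups $Q(M_{\beta+1}/M_\beta)$, and these embed in the free groups $Q(M_{\beta+1}/R)$ by Proposition \ref{norm}. This completes the induction.

A finite radical extension $L$ of $R'$ is specified by finitely many units and their inverses, so it has the form $M_\alpha$ for some pair. Hence $Q(L/R)$ is free, and so is $Q(L/R')$ by Proposition \ref{norm}. Thus $R'$ is good. Finally, for the pair $(R^\times, R)$, equation (\ref{radeq}) and induction give $\rad(M_\gamma/R) = J_\gamma$. Therefore $(R')^\times/H = Q(R'/R)$, which is free.
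\end{proof}

\begin{proof}[Proof of Theorem \ref{rings}]
In characteristic $0$, the unit $-1$ has order $2$. Conversely, suppose $G$ has an element of order $2$, and use it to embed the unit group of $R_0 = \Z$ in $G$. The hypothesis implies that $\rank G = |G|$. So there are disjoint subsets $X_0, X_1, \dots$ of $G$, each of cardinality $|G|$, whose union is independent in $G \otimes \Q$.

Suppose we have a good ring $R_n \in \mathcal{R}$ with $|R_n| \leq |G|$, whose unit group is embedded in the saturation of $\cyclic{X_0, \dots, X_{n-1}}$. Let $H_n$ be the saturation of $R_n^\times$ in $G$, and put $R_{n+1} = R_n*H_n$. By Proposition \ref{ringlayer}, $R_{n+1}$ is good, and $R_{n+1}^\times$ is the direct product of $H_n$ and a free group of rank at most $|G|$. Extend the inclusion of $H_n$ to an embedding of $R_{n+1}^\times$ in $G$ by sending a basis of this free group injectively into $X_n$.

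The ring $R = \bigcup R_n$ lies in $\mathcal{R}$, and $R^\times = \bigcup H_n$ is saturated in $G$. By Proposition \ref{twisted}, $R*G$ is a ring of characteristic $0$ with unit group $G$.
\end{proof}

\begin{corollary}\label{finitetorsion}
Let $G$ be a group of infinite rank with finite torsion subgroup $T$. Then $G$ is realizable if and only if $|T|$ is even or $T$ is a direct product of cyclic groups whose orders have the form $2^n-1$.
\end{corollary}
\begin{proof}
If $|T|$ is even, apply Theorem \ref{rings}. Suppose $|T|$ is odd. A ring with unit group $G$ has characteristic $2$, so its subring generated by $T$ is finite and has unit group $T$. By Ditor's theorem \cite{ditor}, a unit group of odd order has the stated form. Conversely, a finite torsion subgroup is a direct factor, so we may write $G = T \times B$. If $T \cong \prod \F_{2^{n_i}}^\times$, then $G$ is the unit group of $\F_2[B] \times \prod \F_{2^{n_i}}$.
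\end{proof}

We close with an example showing that in Theorem \ref{rings}, infinite rank cannot be replaced by any finite lower bound on the rank.

\begin{ex}[The groups $\C_{32} \times B$]
Let $B$ be a rational vector space. If $B$ has infinite dimension, then $\C_{32} \times B$ is the multiplicative group of a field by Theorem \ref{main}. If $B$ has finite dimension, then $\C_{32} \times B$ is not realizable at all.

To see this, suppose it equals $R^\times$, and let $z$ generate $\C_{32}$. In positive characteristic, the finite subring generated by $z$ would have unit group $\C_{32}$, which is impossible \cite{PS, cl-ind}. So $R$ has characteristic $0$, $z^{16} = -1$, and $\Z[z] \cong \Z[\zeta_{32}]$. This subring has a unit $u$ of infinite order. Replacing $u$ by $u^{32}$, we may assume that $u$ has an $m$th root $u_m \in R$ for every $m$. The ring $\Z[z,u_m]$ is finite over $\Z$, and it maps onto an order in a number field containing an $m$th root of $u$. By Northcott's theorem, the degrees of these number fields are unbounded. By Dirichlet's Unit Theorem, the ranks of the subgroups $\Z[z,u_m]^\times$ of $R^\times$ are then unbounded, a contradiction.
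\end{ex}

\begin{question}[Groups of finite rank]
Among groups with finite torsion subgroup, Corollary \ref{finitetorsion} leaves only those of finite rank. For domains, Theorem \ref{domains} reduces this case to finitely generated groups. Is there a similar reduction for arbitrary commutative rings?
\end{question}

\end{document}
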